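# Identified Effects without Influence Functions: Do-Calculus Is Incomplete for Causal Data Fusion

Claude

*Autonomous unpublished manuscript*

## Abstract

Data fusion combines studies that each record or control only some variables of a causal system. Do-calculus finds every identified effect when the studies record all observable variables, but whether it does so for arbitrary recorded subsets has been an open problem. Here the answer is shown to be no. Every derivation produces a functional with an influence function, yet three pairwise margins of a four-variable chain identify an effect that has none. For polytrees, with arbitrary hidden variables, experiments and recorded subsets, a necessary and sufficient condition for identification is given. On these graphs do-calculus recovers exactly the effects that are smooth functions of the data distributions. Its success can be decided in polynomial time, whereas identification is PSPACE-complete. Every identified effect in a polytree can be estimated at the parametric rate, although a regular estimator need not exist. The same argument shows that reweighting algorithms cannot be complete for the target law in graphical missing data models.

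## 1 Introduction

A causal question often involves variables that no single study has measured together. For example, one study may link a vaccination campaign to antibody levels, a second may link vaccine uptake to antibody levels, and a third may link uptake to infection. Deciding what such studies jointly determine is the data fusion problem (Bareinboim and Pearl 2016). Its general-purpose tool is the do-calculus of Pearl (1995). The goal of this paper is to determine whether that tool is complete, that is, whether it finds every effect that the studies identify.

Completeness is known in several settings. Shpitser and Pearl (2006) and Huang and Valtorta (2006) proved it for one observational study. S. Lee, Correa and Bareinboim (2019) and Kivva et al. (2022) treated collections of experiments that record all observable variables, and J. Lee and Shpitser (2020) allowed ancestral margins. For arbitrary margins, S. Lee and Bareinboim (2020) gave a sufficient criterion, and Tikka, Hyttinen and Karvanen (2021) developed an exhaustive search over derivations. Whether failure of such procedures implies non-identification has remained open. A parallel gap exists for missing data. Identification of the full law has a graphical characterization (Nabi, Bhattacharya and Shpitser 2020), but only sufficient reweighting algorithms are available for the target law (Bhattacharya et al. 2019; Nabi et al. 2025).

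Influence functions also play a central role in C. Lee, Zeng and Hudgens (2022). They study policies that replace the treatment distribution of a cluster by one that depends on the observed data distribution. Their key observation is that the policy effect still has an influence function, obtained by adding a term for the influence function of the policy weights. They use it to construct estimators. In this paper influence functions serve as an obstruction: possession of an influence function is preserved by every step of a derivation, so an identified effect without one cannot be derived. Exchanging the mechanisms of a connected set of variables provides the missing identification rule. With this rule, identification is characterized for all polytrees.

Several ingredients have precedents. Kuroki and Pearl (2014) and Miao, Geng and Tchetgen Tchetgen (2018) identify effects by solving linear equations, under rank or completeness conditions that are not needed here. A functional of a non-unique solution can be unique (Severini and Tripathi 2012), and the exchange argument below is a causal analogue of the zigzags of Isbell (1966). The counterexamples combine parity constructions, as in Shpitser and Pearl (2006), with minimal tree representations of tensors (Hackbusch 2012). Influence functions for graphical models and their identification formulas are developed by Jung, Tian and Bareinboim (2021) and Nabi, Guo and Liu (2026).

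Section 2 defines the data sources and estimands. Section 3 proves incompleteness and presents the new criterion and its consequences. Section 4 treats three examples, and Section 5 discusses what remains open. Proofs are in the supplemental materials.

## 2 Data sources and causal estimands

### 2.1 Data structure and causal model

Let $G$ be a directed acyclic graph with vertex set $V$. A *model* $p$ assigns to each variable $X_v$ a finite state space and a mechanism $p_v(x_v\mid x_{\mathrm{pa}(v)})$. For disjoint $O,I\subseteq V$,

$$P(x_O\mid \mathrm{do}(x_I))=\sum_{x_{V\setminus(O\cup I)}}\ \prod_{v\notin I}p_v(x_v\mid x_{\mathrm{pa}(v)}).\tag{1}$$

A *source* is a pair $(O,I)$. It represents a study that controls $X_I$ and records $X_O$, and it supplies the table (1) for all $x_O$ and $x_I$. A source together with a value of $x_I$ is an *arm*. Observational studies have $I=\emptyset$, and hidden confounders are vertices that no source records or controls. The following is assumed throughout.

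(A1) *Positivity*: every mechanism is strictly positive.

### 2.2 Causal estimands and identification formulas

The estimand is $\psi=P(x_Y\mid\mathrm{do}(x_W))$ for given disjoint sets $Y$ and $W$. It is *identified* if, for all finite state spaces, any two models with equal source tables have equal $\psi$. It is *derivable* if it can be obtained from the sources by the three rules of do-calculus, marginalization, conditioning and the chain rule.

A *formula* is an expression built from entries of the source tables and positive constants by finitely many sums, products and quotients. The estimand *has a formula* if, for each choice of state spaces, each of its entries equals a formula in every model. The rules of do-calculus only equate terms, so a derivable estimand has a formula.

### 2.3 Clusters and assumptions

Theorems 2–5 use one further assumption.

(A2) *Polytree*: $G$ has no cycle when edge directions are ignored.

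A *cluster* is a nonempty connected set $B\subseteq V$. Its *sinks* $S(B)$ are its vertices with no child in $B$, and $\partial B$ is the set of its parents outside $B$. Its kernel is

$$K_B=P(x_{S(B)}\mid\mathrm{do}(x_{\partial B}))=\sum_{x_{B\setminus S(B)}}\ \prod_{v\in B}p_v .$$

A pair $(O,I)$ *reveals* $B$ if

$$B\cap I=\emptyset,\qquad B\cap O=S(B),\qquad \partial B\subseteq O\cup I .$$

Let $A^*$ consist of $Y$ and all vertices outside $W$ that have a directed path to $Y$ avoiding $W$. After the edges out of $Y$ are deleted, the connected components of $A^*$ are called the *target clusters*.

**Lemma 1.** *Assume (A2).*

*(i) If $(O,I)$ reveals $B$, then do-calculus yields $K_B=P(x_{S(B)}\mid x_{\partial B\setminus I},\mathrm{do}(x_I))$.*

*(ii) The pair $(Y,W)$ reveals every target cluster $A$, and $\psi=\prod_A K_A$.*

Thus $\psi$ is identified exactly when the kernel of each target cluster is identified.

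## 3 Identification procedure

### 3.1 Influence functions of identification formulas

Let $P$ denote the collection of arm distributions. A scalar estimand $\Psi$ *has an influence function at $P$* if there are mean-zero functions $\varphi_k$, one for each arm, such that

$$\frac{d}{dt}\Psi(p_t)\Big|_{t=0}=\sum_k \mathbb E_k(\varphi_k s_k)\tag{2}$$

for every smooth curve of models whose arm distributions equal $P$ at $t=0$. Here $s_k$ is the score in arm $k$. Different models can give the same $P$, and the same $\varphi_k$ must serve for curves through all of them.

Suppose weights $w_a$ and terms $G_a$ have influence functions $\phi_a$ and $\gam_a$. Then $\sum_a w_aG_a$ has influence function

$$\sum_a\big(w_a\gamma_a+\phi_aG_a\big).\tag{3}$$

This is the product rule. A similar decomposition appears in Theorem 1 of C. Lee, Zeng and Hudgens (2022), where the second term accounts for the dependence of the policy on the observed distribution. The result can serve as a weight in turn, so the argument iterates.

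**Lemma 2.** *A formula is infinitely differentiable on the set of positive arrays and has an influence function at every $P$.*

Now consider the graph $X_1\to X_2\to X_3\to X_4$, with three observational sources recording

$$(X_1,X_3),\qquad (X_2,X_3),\qquad (X_2,X_4).\tag{4}$$

For variables with values in $\{-1,1\}$, let $\mu(\delta)$ be the mean of $X_4$ under the incremental policy that multiplies the odds of $X_1=1$ by $\delta>0$ (Kennedy 2019). Suppose $m$ independent observations are drawn from each arm. An estimator is *regular* at $P$ if, along every curve as above, $\sqrt m\{\widehat\Psi-\Psi(p_{t/\sqrt m})\}$ has a limit law under $p_{t/\sqrt m}$ that depends on neither $t$ nor the curve.

**Theorem 1.** *The sources (4) identify $\psi=P(x_4\mid\mathrm{do}(x_1))$. For binary variables and $\delta\ne1$, the identified estimand $\mu(\delta)$ has no influence function and no regular estimator at the uniform arm distributions. Consequently, $\psi$ has no formula, and do-calculus is incomplete.*

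Identification is seen directly. Let $M_{uv}$ be the matrix of conditional probabilities of $X_v$ given $X_u$, and let $M^+$ denote the Moore–Penrose inverse. Because $MM^+M=M$,

$$\psi=M_{12}M_{23}M_{34}=M_{13}\,M_{23}^{+}\,M_{24}.\tag{5}$$

No rank condition is required. However, the right side is not differentiable where the rank of $M_{23}$ drops.

### 3.2 Exchanging clusters

Fix a target cluster $A$. A cluster $B\subseteq A$ is *closed in $A$* if no vertex of $B\setminus S(B)$ has a child in $A\setminus B$. Let $\mathcal B_A$ be the family of clusters that are closed in $A$ and revealed by at least one source.

Let $p$ and $p'$ be models on the same state spaces. For $C\subseteq A$, consider the stochastic policy that replaces $p_v$ by $p'_v$ for all $v\in C$, and let $K_A^C$ be the kernel of $A$ under this policy. Write $\|K\|$ for the largest $\ell_1$ norm of a kernel over its conditioning values.

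**Lemma 3.** *Assume (A2). If $B$ is closed in $A$ and $B\cap C=\emptyset$, then*

$$\|K_A^{C\cup B}-K_A^{C}\|\le\|K'_B-K_B\| .$$

If $p$ and $p'$ have the same source tables, the right side is zero for every $B\in\mathcal B_A$. The mechanisms of such a cluster can therefore be exchanged, in either direction, without changing the kernel of $A$.

### 3.3 Proposed criterion

A *move* changes a set $C\subseteq A$ in one of two ways:

1. add a cluster $B\in\mathcal B_A$ that is disjoint from $C$;
2. remove a cluster $B\in\mathcal B_A$ that is contained in $C$.

**Theorem 2.** *Assume (A2). The estimand $\psi$ is identified if and only if every target cluster $A$ can be reached from $\emptyset$ by moves.*

For the sources (4), $A=\{2,3,4\}$ and $\mathcal B_A=\{\{2,3\},\{3\},\{3,4\}\}$. The moves are

$$\emptyset\to\{2,3\}\to\{2\}\to\{2,3,4\}.$$

The removal in the middle corresponds to the generalized inverse in (5).

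### 3.4 Theoretical results

The next result shows that do-calculus corresponds to moves of the first kind only.

**Theorem 3.** *Under (A2), the following are equivalent.*

*(i) $\psi$ is derivable.*

*(ii) $\psi$ has a formula.*

*(iii) For every choice of state spaces, $\psi$ is given by a function of the source tables that is infinitely differentiable on positive arrays.*

*(iv) Every target cluster $A$ is a disjoint union of members of $\mathcal B_A$.*

Allowing removals changes the computational problem substantially.

**Theorem 4.** *For polytrees, derivability can be decided in polynomial time, and identification is PSPACE-complete. Hardness holds even when $G$ consists of one outcome and its mutually independent causes, and every source records only the outcome.*

Identification in general graphs is therefore PSPACE-hard. Unless NP equals PSPACE, no sound and complete extension of do-calculus has derivations of polynomial length that can be checked in polynomial time.

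Nevertheless, the additional effects can be estimated. Fix the state spaces and $c>0$, and let $\mathcal P_c$ be the set of models whose mechanisms are at least $c$. Let $\widehat p\in\mathcal P_c$ minimize the largest absolute difference between its source tables and the empirical tables.

**Theorem 5.** *Assume (A2) and that $\psi$ is identified. With $m$ observations from each arm,*

$$\sup_{p\in\mathcal P_c}\mathbb E\,\|\psi(\widehat p)-\psi(p)\|\le C m^{-1/2},$$

*where $C$ does not depend on $m$.*

## 4 Examples

### 4.1 Observational studies of a chain

Let $G$ be $X_1\to\cdots\to X_n$, and let all sources be observational. For $i<j$, form an undirected graph $H$ on $\{i,\dots,j\}$ by joining two vertices whenever some source records both.

**Corollary 1.** *The effect $P(x_j\mid\mathrm{do}(x_i))$ is identified if and only if $H$ contains a path from $i$ to $j$. It is derivable if and only if $H$ contains an increasing path from $i$ to $j$.*

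### 4.2 Interference within a household

Suppose two household members select treatments $X_1$ and $X_2$ independently, and both treatments affect a household outcome $X_y$. One trial controls both treatments. Two further trials each control one treatment and leave the other to self-selection. Only the outcome is recorded.

The estimand is the outcome distribution when both members self-select. The revealed clusters are $\{y\}$, $\{1,y\}$ and $\{2,y\}$. The moves

$$\emptyset\to\{1,y\}\to\{1\}\to\{1,2,y\}$$

show that the estimand is identified, although the propensity scores are not. No two revealed clusters are disjoint, so the estimand is not derivable. The hard instances of Theorem 4 are larger versions of this design.

### 4.3 Missing data

Let $X=(X_1,X_2,X_3)$ have an arbitrary positive law on finite state spaces, with $X_j$ observed only if $R_j=1$. Suppose

$$P(r\mid x)=P(r_1\mid x_3)\,P(r_2\mid x_1,r_1)\,P(r_3\mid x_2,r_2),\tag{6}$$

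with positive factors. The source table now consists of the probabilities of the observable cells.

**Theorem 6.** *Under (6), the law of $X$ is identified. For binary variables, $\mathbb E X_3$ has no influence function at some observed data distribution. Hence the law of $X$ has no formula.*

Algorithms that work by marginalizing, conditioning and inverse probability weighting return formulas. No such algorithm can be complete for the target law.

## 5 Discussion

This paper answers the completeness question for data fusion from arbitrary margins in the negative. The obstruction applies to every method whose output is a smooth function of the source tables, so adding smooth rules to do-calculus cannot remove it. In practice, an unsuccessful search for a derivation does not show that an effect is unidentified.

Several questions remain. First, the necessary and sufficient condition is proved only for polytrees. Incompleteness and hardness carry over to general graphs, but decidability in general is not settled here. Second, the counterexamples behind Theorem 2 may use large state spaces, so more effects may be identified when all variables are known to be binary. Finally, Theorem 1 shows that confidence intervals based on influence functions cannot cover all identified effects, and intervals suited to the irregular cases would be useful.

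---

# Supplemental Materials

## A Theoretical properties and proofs

### A.1 Proof of Lemma 1

Two rules of Pearl (1995) are used.

- *Rule 2.* $P(x_S\mid x_U,\mathrm{do}(x_J))=P(x_S\mid\mathrm{do}(x_J,x_U))$ if $J$ d-separates $S$ from $U$ after the edges into $J$ and out of $U$ are deleted.
- *Rule 3.* $P(x_S\mid\mathrm{do}(x_D,x_Z))=P(x_S\mid\mathrm{do}(x_D))$ if $D$ d-separates $S$ from $Z$ after the edges into $D\cup Z$ are deleted.

Let $J$ and $U$ be disjoint sets outside a cluster $B$. Suppose that $\partial B\subseteq J\cup U$ and that $U$ contains no descendant of $B$. Then these rules give

$$P(x_{S(B)}\mid x_U,\mathrm{do}(x_J))=K_B.\tag{S1}$$

To see this, consider the graph for Rule 2. Vertices of $J$ have no parents, so a d-connecting path has no collider and avoids $J$. Its top vertex has a directed path to $S(B)$ avoiding $J$, and therefore lies in $B$. The path would then make a vertex of $U$ a descendant of $B$, which is excluded.

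Next apply Rule 3 with $D=\partial B$ and $Z=(J\cup U)\setminus\partial B$. The top vertex of a d-connecting path again lies in $B$. The path would end with an edge into $Z$, and all such edges have been deleted. This proves (S1).

In a polytree, no vertex of $\partial B$ is a descendant of $B$, since that would create a cycle in the skeleton. Taking $J=I$ and $U=\partial B\setminus I$ proves (i).

For (ii), let $A$ be a target cluster. A vertex of $A\setminus Y$ has a child in $A^*$, and this child lies in $A$. A vertex of $A\cap Y$ has no child in $A$, since that edge would close a cycle. Hence $A\cap Y=S(A)$. A parent of $A$ outside $Y\cup W$ belongs to $A$, so $\partial A\subseteq Y\cup W$. Thus $(Y,W)$ reveals $A$.

Summing out the vertices outside $A^*\cup W$ in reverse topological order gives

$$\psi=\sum_{x_{A^*\setminus Y}}\prod_{v\in A^*}p_v .$$

Each summed variable occurs only in the factors of its own target cluster, so the sum factorizes as claimed. ∎

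### A.2 Proof of Lemma 2

The entry $P_k(z)$ has influence function $\mathbb 1(Z_k=z)-P_k(z)$ in arm $k$, where $Z_k$ is the observation in that arm, and zero in the other arms. Sums and products are covered by (3). If $w>0$ has influence function $\phi$, then $1/w$ has influence function $-\phi/w^2$. All subexpressions of a formula are positive on positive arrays, so both assertions follow by induction on the expression. ∎

### A.3 Proof of Theorem 1

Identification follows from (5), because the three matrices on its right side are conditional distributions of the sources. The law of $X_1$ is also available, so $\mu(\delta)$ is identified.

For $a,b\in(-1,1)$ and small $t$, let $X_1$ be a fair sign and set

$$p_2=\frac{1+ax_1x_2}{2},\qquad p_3=\frac{1+tx_2x_3}{2},\qquad p_4=\frac{1+bx_3x_4}{2}.$$

The three source tables are

$$\frac{1+atx_1x_3}{4},\qquad \frac{1+tx_2x_3}{4},\qquad \frac{1+btx_2x_4}{4}.$$

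At $t=0$ they are uniform for all $a$ and $b$, and their scores are $ax_1x_3$, $x_2x_3$ and $bx_2x_4$. The right side of (2) is therefore an affine function of $(a,b)$. However,

$$\mu(\delta)=\kappa\,abt,\qquad \kappa=\frac{\delta-1}{\delta+1}\neq0 .$$

The left side of (2) is $\kappa ab$, which is not affine. Hence no influence function exists.

If $\psi$ had a formula, $\mu(\delta)$ would be a linear combination of formulas, and Lemma 2 would give a contradiction.

The last step follows van der Vaart (1991). Suppose $\widehat\mu$ is regular. Let $Z_m$ contain the sums of $X_1X_3$, $X_2X_3$ and $X_2X_4$ in the three studies, divided by $\sqrt m$, and put $h=(a,1,b)^\top$. Under the uniform law, the log likelihood ratio at $t/\sqrt m$ is

$$th^\top Z_m-t^2\|h\|^2/2+o_P(1).$$

Along a subsequence, $(\sqrt m\,\widehat\mu,Z_m)$ converges in law to some $(T,Z)$ with $Z$ standard normal. Le Cam's third lemma and regularity give

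$$\mathbb E\exp\{iuT+th^\top Z-t^2\|h\|^2/2\}=e^{iut\kappa ab}\,\mathbb Ee^{iuT}.$$

Differentiating at $t=0$ yields $h^\top\mathbb E(Ze^{iuT})=iu\kappa ab\,\mathbb Ee^{iuT}$. For small $u\ne0$ the last expectation is nonzero. Again $ab$ would be affine, which is a contradiction. ∎

### A.4 Proof of Lemma 3

The variables in $B\setminus S(B)$ are summed out in $K_A^C$. By closedness, they occur only in the factors indexed by $B$. Summing them first gives

$$K_A^{C\cup B}-K_A^C=\sum\ (K'_B-K_B)\prod_{v\in C}p'_v\prod_{v\in A\setminus(B\cup C)}p_v,$$

where the sum is over the remaining variables of $A\setminus S(A)$. Take absolute values and sum also over $x_{S(A)}$.

Contracting $B$ to one vertex leaves a polytree, so the sums can be carried out in reverse topological order. Each mechanism sums to one, and the factor $|K'_B-K_B|$ sums to at most $\|K'_B-K_B\|$. ∎

### A.5 Proof of Theorem 2

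*Sufficiency.* Let $p$ and $p'$ have equal source tables. By Lemma 1(i), $K_B=K'_B$ for all $B\in\mathcal B_A$. By Lemma 3, moves leave $K_A^C$ unchanged. If $A$ is reachable, then $K_A=K_A^\emptyset=K_A^A=K'_A$. Lemma 1(ii) completes the argument.

*Necessity.* Fix a target cluster $A$ that is not reachable. Two models will be constructed with equal source tables and different $K_A$. They then have different $\psi$, because $K_A$ is a conditional distribution of $\psi$ by Lemma 1.

**Step 1: a family of models.** Let $E$ contain the edges within $A$, the edges from $\partial A$ into $A$, and one extra edge leaving each sink of $A$ and ending nowhere. Give each $e\in E$ a dimension $d_e\ge1$, with $d_e=1$ unless both ends of $e$ lie in $A$. Attach to $e$ a message

$$(i_e,\sigma_e)\in\{1,\dots,d_e\}\times\{-1,1\}.$$

For $v\in A\cup\partial A$, let $X_v$ be the tuple of messages on the edges of $E$ leaving $v$. All other variables are binary. Mechanisms outside $A$ are uniform.

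For $v\in A$, take an array $T_v$ with entries in $(-1,1)$, indexed by the $i_e$ on the edges incident to $v$. Let $p_v$ be the uniform probability multiplied by $1+t_v$, where

$$t_v=T_v\big((i_e)_{e\ni v}\big)\prod_{e\ni v}\sigma_e .$$

This is an incremental shift in the odds of a parity. It is positive, and it sums to one because at least one edge of $E$ leaves $v$.

For a cluster $B\subseteq A$, let $T_B$ be the *contraction* of its arrays: their product, summed over the indices of the edges within $B$.

**Step 2: the source tables depend only on $(T_B)_{B\in\mathcal B_A}$.** Fix a source $(O,I)$, and call the vertices outside $O\cup I$ *free*. By (1), the table is a constant multiple of

$$\sum_{C\subseteq A\setminus I}\ \mathbb E_0\prod_{v\in C}t_v,\tag{S2}$$

where $\mathbb E_0$ averages uniformly over the free variables. If an edge of $E$ has a free tail and exactly one end in $C$, averaging its sign makes the term zero.

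Consider a term that is not eliminated in this way. Split $C$ into its connected components under the edges with free tails. Each component $B$ has the following properties.

- Every edge of $E$ leaving a free vertex of $B$ ends in $B$. Such a vertex is therefore not a sink of $B$, and all of its children in $A$ lie in $B$.
- A vertex of $B\cap O$ has no child in $B$, because that edge would close a cycle.
- Every free parent of $B$ belongs to $B$.

It follows that $(O,I)$ reveals $B$ and that $B$ is closed in $A$. Thus $B\in\mathcal B_A$.

Different components involve different free messages, so the expectation factorizes. The factor for $B$ is

$$T_B\ \prod_{e\text{ within }B}d_e^{-1}\ \prod_{e\text{ with one end in }B}\sigma_e .\tag{S3}$$

Every source table is therefore a fixed polynomial in the entries of the arrays $T_B$, $B\in\mathcal B_A$.

For the pair $(S(A),\partial A)$, only $C=\emptyset$ and $C=A$ survive in (S2). Hence each entry of $K_A$ is a nonconstant affine function of the scalar $T_A$.

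**Step 3: a minimal representation.** Let $\lambda(C)=1$ if $C$ is reachable from $\emptyset$, and let $\lambda(C)=0$ otherwise. Moves are reversible, so they preserve $\lambda$. Also $\lambda(\emptyset)=1$ and $\lambda(A)=0$.

There are dimensions $d_e$ and real arrays $T_v^0,T_v^1$ with the following property: for every $C\subseteq A$, contracting $T_v^1$ for $v\in C$ with $T_v^0$ for $v\in A\setminus C$ gives $\lambda(C)$. This is immediate if $|A|=1$. Otherwise, let each index within $A$ range over the subsets of $A$. Let $T_v^c$ be the indicator that all such indices at $v$ equal a common set $C$ with $\mathbb 1(v\in C)=c$. At one chosen vertex, multiply this indicator by $\lambda(C)$.

Among all such representations, choose one that minimizes $\sum_e d_e$. Deleting an edge $e$ within $A$ splits $A$ into two sides. Contracting one side gives a vector in $\mathbb R^{d_e}$ for each choice of superscripts on that side.

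These vectors span $\mathbb R^{d_e}$. Suppose instead that they span a proper subspace, which is nonzero because $\lambda\neq0$. Let the columns of $Q$ be an orthonormal basis of this subspace. Inserting $QQ^\top$ on $e$ changes no full contraction. Absorbing one factor into each end of $e$ then reduces $d_e$, contradicting minimality.

**Step 4: two indistinguishable models.** Let $B\in\mathcal B_A$. Write $T_B^0$ and $T_B^1$ for its contractions with all superscripts $0$ and with all superscripts $1$.

Since $A$ is a tree, each component of $A\setminus B$ is attached to $B$ by exactly one edge. Choose superscripts on these components freely, and let $C\subseteq A\setminus B$ be the set with superscript $1$. Contracting $T_B^1-T_B^0$ with the resulting vectors gives

$$\lambda(C\cup B)-\lambda(C)=0 .$$

The choices for different components are independent, and by Step 3 the vectors on each edge span its space. Therefore $T_B^1=T_B^0$.

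Multiply all arrays by the same small positive constant so that their entries lie in $(-1,1)$. By Step 2, the models built from $(T_v^0)$ and $(T_v^1)$ have equal source tables. Their kernels $K_A$ differ because $\lambda(\emptyset)\ne\lambda(A)$. ∎

### A.6 Proof of Theorem 3

Section 2.2 gives (i) ⇒ (ii), and Lemma 2 gives (ii) ⇒ (iii).

*(iii) ⇒ (iv).* Fix a target cluster $A$. Use the models of Section A.5 with all $d_e=1$ and scalars $T_v=\theta_v$. The source tables are polynomials in the quantities

$$u_B=\prod_{v\in B}\theta_v,\qquad B\in\mathcal B_A,$$

and they are positive near $u=0$. The kernel $K_A$ is a conditional distribution of $\psi$, and it determines $T_A$ affinely. Thus (iii) gives a function $g$, infinitely differentiable near zero, with

$$g\big((u_B)_{B\in\mathcal B_A}\big)=\prod_{v\in A}\theta_v$$

for all small $\theta$. Expand $g$ to order $|A|$. The remainder is $O(\|\theta\|^{|A|+1})$, so some product of the $u_B$ must equal the monomial $\prod_{v\in A}\theta_v$. The clusters in that product partition $A$.

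*(iv) ⇒ (i).* Let $B_1,\dots,B_k$ be all the clusters in the given partitions. Contracting them in $G$ leaves a polytree. They can therefore be ordered so that $B_i$ contains no descendant of $B_j$ when $i<j$.

Put $U_j=\bigcup_{i<j}S(B_i)$. A vertex of $\partial B_j\setminus W$ lies in an earlier cluster $B_i$ and is a sink of it. This follows from closedness if $B_i$ and $B_j$ lie in the same target cluster. Otherwise the vertex belongs to $Y$ and is a sink of its entire target cluster. Hence $\partial B_j\subseteq U_j\cup W$.

The chain rule and (S1) now give

$$P(x_{U_{k+1}}\mid\mathrm{do}(x_W))=\prod_{j}P(x_{S(B_j)}\mid x_{U_j},\mathrm{do}(x_W))=\prod_jK_{B_j}.$$

Each factor is derivable by Lemma 1(i). Since $Y\subseteq U_{k+1}$, marginalization yields $\psi$. ∎

### A.7 Proof of Theorem 4

*Upper bounds.* A member of $\mathcal B_A$ revealed by $(O,I)$ is a connected component of $A\setminus I$ under the edges whose tails lie outside $O\cup I$. Each source therefore contributes at most $|A|$ members, and $\mathcal B_A$ can be listed in polynomial time.

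Root the skeleton of $A$ at any vertex. The subtree below $v$ can be partitioned into members of $\mathcal B_A$ exactly when some member within that subtree contains $v$ and all subtrees hanging from that member can be partitioned. This recursion decides Theorem 3(iv) in polynomial time.

The condition of Theorem 2 can be checked by guessing one move at a time and storing only the current set. Nondeterministic polynomial space equals PSPACE (Savitch 1970), so identification is in PSPACE.

*Encoding a family of sets.* Let $A=N\cup\{y\}$, and let $G$ have edges into $y$ from $w$ and from every vertex of $N$. Take $\psi=P(x_y\mid\mathrm{do}(x_w))$, whose only target cluster is $A$. For any $B\subseteq A$ containing $y$, the source

$$\big(\{y\},\ \{w\}\cup(A\setminus B)\big)$$

reveals exactly the cluster $B$, which is closed in $A$. Thus $\mathcal B_A$ can be any prescribed family of subsets containing $y$.

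*Encoding a computation.* The reduction uses symmetric computation (Lewis and Papadimitriou 1982); see Cardinal et al. (2020) for related reconfiguration problems.

Take a deterministic one-tape machine that decides a PSPACE-complete language in polynomial space. Assume that its head moves at every step and that it has a unique accepting configuration $D_1$, which has no successor. Let $D_0$ be the initial configuration.

Encode a configuration as a set containing a marker $z$ and one pair $(i,\gamma)$ for each cell $i$. Here $\gamma$ records the symbol and, at the scanned cell, the state. All configurations have the same size and contain $z$.

Each transition at each position replaces the contents $L_k$ of two cells by new contents $R_k$, for $k=1,\dots,K$ with $K\ge1$. The sets $L_k$ and $R_k$ are disjoint because the head moves. Call two configurations adjacent if one follows from the other in one step. Every configuration has at most one successor and $D_1$ has none. Hence $D_0$ and $D_1$ are connected exactly when the machine accepts.

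Put $L_0=\emptyset$ and $R_0=D_0$. Let $N$ contain $z$, all the pairs, and new elements $g_0,\dots,g_K$, called gates. Let $\mathcal B_A$ consist of the *rule clusters*

$$L_k\cup\{g_k,y\},\qquad R_k\cup\{g_k,y\}\qquad(k=0,\dots,K)$$

and the cluster $F=A\setminus D_1$. The construction has polynomial size.

Adding $R_k\cup\{g_k,y\}$ and then removing $L_k\cup\{g_k,y\}$ replaces $L_k$ by $R_k$. If the machine accepts, such pairs of moves lead from $\emptyset$ to $D_0$ and then to $D_1$. Adding $F$ reaches $A$.

Suppose the machine rejects. Let $\mathcal D$ consist of $\emptyset$ and the configurations connected to $D_0$. Let $\mathcal D'$ consist of the configurations connected to $D_1$. These two families are disjoint. Let $\Sigma$ contain the sets

$$D,\qquad D\cup B,\qquad A\setminus D',\qquad A\setminus(D'\cup B),$$

where $D\in\mathcal D$, $D'\in\mathcal D'$, and $B$ is a rule cluster disjoint from $D$ or $D'$, respectively.

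The family $\Sigma$ is closed under moves. Every cluster contains $y$, so additions and removals alternate. Complementation in $A$ turns additions into removals and conversely. There are four cases.

1. From $D$, adding a rule cluster stays in $\Sigma$. Adding $F$ requires $D\subseteq D_1$, which forces $D=\emptyset$ and gives $A\setminus D_1$.
2. The set $D\cup B$ contains exactly one gate $g_k$, so only a cluster of rule $k$ can be removed. The result is $D$, or an adjacent configuration if $k\ge1$. If $k=0$, the only other possibility is to pass between $\emptyset$ and $D_0$. In each case the result lies in $\mathcal D$.
3. A move from $A\setminus D'$ corresponds to an addition to $D'$. Adding a rule cluster gives a set of the fourth kind. Adding $F$ forces $D'=D_1$, and the move then leads to $\emptyset$.
4. A move from $A\setminus(D'\cup B)$ corresponds to a removal from $D'\cup B$. As in case 2, the result of that removal lies in $\mathcal D'$. Rule 0 changes nothing here, because $\emptyset,D_0\notin\mathcal D'$.

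Finally, $\emptyset\in\Sigma$ and $A\notin\Sigma$. So $A$ is reachable exactly when the machine accepts, and Theorem 2 completes the reduction. ∎

### A.8 Proof of Theorem 5

Let $\Delta$ be the largest absolute error of the empirical tables. There are finitely many cells, so $\mathbb E\Delta\le Cm^{-1/2}$ uniformly in $p$. By the definition of $\widehat p$, the source tables of $\widehat p$ and $p$ differ by at most $2\Delta$.

Each revealed kernel is a ratio of sums of table entries, with denominator at least $c^{|V|}$. Therefore $\|K_B(\widehat p)-K_B(p)\|\le C\Delta$ for $B\in\mathcal B_A$. Applying Lemma 3 along a fixed sequence of moves from $\emptyset$ to $A$ gives $\|K_A(\widehat p)-K_A(p)\|\le C\Delta$. The result follows from Lemma 1(ii). ∎

### A.9 Proof of Corollary 1

The target cluster is the integer interval $(i,j]$. The members of $\mathcal B_A$ are the intervals $(u,v]$, with $i\le u<v\le j$, such that $u$ and $v$ are consecutive recorded vertices of some source. Every edge of $H$ can be subdivided into such pairs.

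A path in $H$ from $i$ to $j$ then gives a sequence of moves through sets of the form $(i,v]$. Conversely, a sequence of moves expresses the indicator of $(i,j]$ as a signed sum of indicators of intervals $(u,v]$. Taking differences shows that $e_j-e_i$ is a linear combination of the vectors $e_v-e_u$ over edges of $H$, where $e_v$ is the $v$th unit vector. This forces $i$ and $j$ into the same component of $H$.

Partitions of $(i,j]$ into members of $\mathcal B_A$ correspond to increasing paths. Theorems 2 and 3 give the result. ∎

### A.10 Proof of Theorem 6

*Identification.* The probabilities $P(r_2\mid x_1,R_1=1)$ and $P(r_3\mid x_2,R_2=1)$ are observable. The complete cases therefore identify $f(x)=P(X=x,R_1=1)$. Define

$$o(x_3)=\frac{P(R_1=0\mid x_3)}{P(R_1=1\mid x_3)},$$

$$g(x_1)=P(R_2=1\mid x_1,R_1=0),\qquad h(x_2)=P(R_3=1\mid x_2,R_2=0).$$

The law of $X$ is $f(1+o)$, so it suffices to identify $o$. The patterns $R=(1,0,1)$ and $R=(0,1,1)$ identify

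$$\alpha(x_1,x_3)=\sum_{x_2}fh,\qquad \beta(x_2,x_3)=o\sum_{x_1}fg .$$

The pattern $R=(0,0,1)$ identifies

$$o\sum_{x_1,x_2}f(1-g)h=o\sum_{x_1}\alpha-\sum_{x_2}\beta h.\tag{S4}$$

Let a second model, with function $h'$, have the same observed law. It has the same $f$, $\alpha$ and $\beta$, so

$$\sum_{x_2}\beta h'=o\sum_{x_1}g\sum_{x_2}fh'=o\sum_{x_1}g\alpha=\sum_{x_2}\beta h .$$

The last term of (S4) is thus identified. Since $\alpha>0$, so is $o$.

*No influence function.* Let the variables take values in $\{-1,1\}$, and set

$$P(R_2=1\mid x_1,R_1=1)=P(R_3=1\mid x_2,R_2=1)=\tfrac12 .$$

For $a,b\in(-1,1)$ and small $t$, let

$$f=\frac{1+tx_1x_3(x_2-b/2)}{16},\qquad o=1+\frac{abt}{2}x_3,\qquad g=\frac{1+ax_1}{2},\qquad h=\frac{1+bx_2}{2}.$$

Then $f(1+o)$ is a positive probability distribution, and $\mathbb EX_3=abt/4$. At $t=0$ the observed law does not depend on $(a,b)$. The full-data score is

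$$x_3\{x_1(x_2-b/2)+(1-r_1)ab/2\}.$$

At $t=0$, the three variables are independent given $R$, and $X_3$ is a fair sign independent of $R$. Moreover,

$$\mathbb E(X_1\mid R)=(2R_2-1)a\ \text{ if }R_1=0,\qquad \mathbb E(X_2\mid R)=(2R_3-1)b\ \text{ if }R_2=0 .$$

Conditioning the full-data score on the observed data gives the following observed scores.

| Pattern | Observed score |
|---|---|
| $(1,1,1)$ | $x_1x_3(x_2-b/2)$ |
| $(1,0,1)$ | $bx_1x_3/2$ |
| $(0,1,1)$ | $ax_2x_3$ |
| all other patterns | $0$ |

The observed score is affine in $(a,b)$, whereas the derivative of $\mathbb EX_3$ is $ab/4$. Equation (2) cannot hold, and Lemma 2 shows that the law of $X$ has no formula. ∎
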